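\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Thresholding without mean convexity]{Strong convergence of the thresholding scheme without mean convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-phase thresholding scheme of Merriman, Bence and Osher past singularities, with no sign condition on the mean curvature. In every dimension, its energies converge, uniformly in time and without passing to a subsequence, when the scheme starts from almost any superlevel set of a smooth function. This confirms a conjecture of Kr\"amer and Laux. In $\R^3$ the same holds for every smooth initial set whose level set flow does not fatten. The proof combines an unconditional sharp dissipation inequality for the scheme with an energy identity for generic level sets of mean curvature flow. For non-negative anisotropic kernels, the energies converge in the mean over the levels.

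\medskip
\noindent\textbf{MSC 2020}: 53E10, 65M12 (primary), 35D40, 49Q20 (secondary)
\end{abstract}

\maketitle

\section{Introduction}

The thresholding scheme \cite{MBO} moves a set in $\R^d$, $d\ge2$, by convolving its characteristic function with a kernel and cutting the result at height $1/2$. Given a kernel $K$ and a time step $h>0$, put $K_h=h^{-d/2}K(\cdot/\sqrt h)$ and
\[
T_hE\coloneqq\{K_h*\chi_E>1/2\},\qquad E_h(t)\coloneqq T_h^{\lfloor t/h\rfloor}E_0 .
\]
The original choice is the Gaussian $G(z)=(4\pi)^{-d/2}e^{-|z|^2/4}$. Up to fattening, the sets $E_h(t)$ then converge to the level set solution of mean curvature flow \cite{Evans,BG}. Other non-negative kernels lead to anisotropic flows \cite{IPS}. Esedo\u{g}lu and Otto \cite{EO} recognized the scheme as a minimizing movement for the energy
\[
P_{K,h}(E)\coloneqq\frac1{\sqrt h}\int_{E^c}K_h*\chi_E\,dx .
\]
This energy approximates the perimeter $P_{\sigma_K}$ with surface tension $\sigma_K(\nu)=\frac12\int|\nu\cdot z|K(z)\,dz$. We abbreviate $P_h=P_{G,h}$ and note that $P_{\sigma_G}=c_0P$, where $P$ is the usual perimeter and $c_0=1/\sqrt\pi$.

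The convergence theory built on this variational structure is conditional. We quote it in the two-phase form recorded in \cite[Theorem 1.1]{FL}.

\begin{theorem}[Laux and Otto \cite{LO1,LO2,LO3}]\label{thm:LO}
Let $K=G$, let $E_0$ have finite perimeter, and let $E_h\to E$ in $L^1(\R^d\times(0,T))$ along a sequence $h\downarrow0$. If
\begin{equation}\label{eq:assumption}
\int_0^TP_{K,h}(E_h(t))\,dt\longrightarrow\int_0^TP_{\sigma_K}(E(t))\,dt,
\end{equation}
then $E$ is a distributional solution of mean curvature flow, a unit-density Brakke flow, and a solution in the sense of De Giorgi.
\end{theorem}

Assumption \eqref{eq:assumption} is known as long as the limit flow is smooth \cite{SY}. Past singularities, Fuchs and Laux \cite{FL} verified it for finite intersections of strictly mean convex sets. Kr\"amer and Laux \cite{KL} recently proved convergence of the energy, integrated over all levels, for a different scheme, a time-continuous Gaussian median filter. They conjecture that thresholding itself converges strongly for generic initial conditions. Our main result proves this.

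Let $E_0$ be a bounded open set with smooth boundary and $E(t)$ its level set evolution. We say that thresholding \emph{converges strongly} from $E_0$ if $E_h(t)\to E(t)$ in $L^1$ for a.e.\ $t$ and
\[
\lim_{h\downarrow0}\ \sup_{t\ge0}\big|P_h(E_h(t))-e(t)\big|=0,
\]
where $e$ is a continuous function with $e(t)=c_0P(E(t))$ for a.e.\ $t$. This implies \eqref{eq:assumption} for every $T$ and every sequence $h\downarrow0$.

\begin{theorem}\label{thm:main}
Let $K=G$.
\begin{enumerate}[label=(\roman*)]
\item For every $d\ge2$ and every non-negative $u_0\in C_c^\infty(\R^d)$, thresholding converges strongly from $\{u_0>s\}$ for almost every $s>0$.
\item If $d=3$, it converges strongly from every smooth bounded open set whose boundary does not fatten under level set flow.
\item For every $d\ge2$, it converges strongly from every smooth bounded open set that is strictly star-shaped ($x\cdot\nu>0$) or weakly mean convex ($H\ge0$).
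\end{enumerate}
\end{theorem}

Thus any smooth bounded set becomes a good initial datum once its boundary is moved by almost any small distance in the normal direction. Part (ii) uses the regularity theory of Bamler and Kleiner \cite{BK}. By \cite[Corollary 1.3]{BK}, it covers every domain bounded by a smoothly embedded $2$-sphere.

Our second result concerns the admissible kernels of Definition~\ref{def:kernel}. They include all kernels in the main theorem of \cite{FL}.

\begin{theorem}\label{thm:aniso}
Let $K$ be admissible and $0\le u_0\in C_c^\infty(\R^d)$. Let $E_h^s(t)$ and $E^s(t)$ be the evolutions of $\{u_0>s\}$ by thresholding and by the limiting level set flow. Then for every $T>0$
\[
\lim_{h\downarrow0}\int_0^\infty\!\!\int_0^T\big|P_{K,h}(E^s_h(t))-P_{\sigma_K}(E^s(t))\big|\,dt\,ds=0 .
\]
In particular, every sequence $h\downarrow0$ has a subsequence along which \eqref{eq:assumption} holds for almost every $s>0$.
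\end{theorem}

For $d\ge4$, or for anisotropic kernels, we do not decide the case of an arbitrary prescribed non-fattening set. For a prescribed mean convex set with corners, or with an anisotropic kernel, the result to use is still that of \cite{FL}.

\medskip

The proof in \cite{FL}, like its predecessor \cite{DL} for the Almgren--Taylor--Wang scheme, rests on outward minimality, which is lost once $H$ changes sign. Without a sign condition, much is known about the limit flow. Generic level sets are unit-density Brakke flows \cite{ES4} and distributional solutions \cite{UL}; see \cite{Ilmanen,ADMS} for non-fattening flows and \cite{DS} for flat flows. These results do not show that a time-discrete scheme carries no excess energy.

We obtain this from two estimates, following a principle familiar from Sandier and Serfaty \cite{SS}. The scheme always loses \emph{at least} the energy $c_0\iint V^2$, where $V$ is the normal velocity of the limit (Theorem~\ref{thm:diss}). A generic level set loses \emph{exactly} the area $\iint V^2$ (Theorem~\ref{thm:balance}). No room is left for an excess. The second statement appears to be new in its own right. Such identities were proved by Metzger and Schulze \cite{MS} for mean convex flows and by Payne \cite{Payne} under hypotheses on the blow-ups. Our proof needs no information on the singularities.

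Theorem~\ref{thm:aniso} follows instead the strategy of \cite{ES4,KL}, which is based on an $L^1$ bound for the curvature. The new point is a monotone quantity that gives this bound in discrete time and for all non-negative even kernels.

\medskip

Section~\ref{sec:prop} collects properties of the energies and of the level set formulation. Section~\ref{sec:diss} proves the dissipation inequality. Section~\ref{sec:flow} states the results on the limit flow, whose proofs are postponed to Section~\ref{sec:proofs}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:conv} and Theorem~\ref{thm:aniso} in Section~\ref{sec:kernels}. In Sections~\ref{sec:diss}--\ref{sec:proofs} the kernel is $G$.

\section{Properties of the thresholding energies}\label{sec:prop}

\begin{definition}\label{def:kernel}
A kernel $K\colon\R^d\to[0,\infty)$ is \emph{admissible} if it is continuous and even, $\int K=1$, $K(z)\le C(1+|z|)^{-p}$ for some $p>d+2$, and $K$ has positive integral over every hyperplane through the origin.
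\end{definition}

\subsection{The two-step energy}

For bounded measurable sets $A,B$ let
\[
J_h(A,B)\coloneqq\frac1{2\sqrt h}\iint K_h(x-y)\,|\chi_A(x)-\chi_B(y)|\,dx\,dy .
\]
This is symmetric, and $J_h(A,A)=P_{K,h}(A)$. Such functionals are classical for threshold networks \cite{GFP}. Write $E_k=T_h^kE_0$ and $\chi_k=\chi_{E_k}$. By the definition of $T_h$, for every $x$ and both $c\in\{0,1\}$,
\begin{equation}\label{eq:min}
\int K_h(x-y)\,|\chi_{k+1}(x)-\chi_k(y)|\,dy\le\int K_h(x-y)\,|c-\chi_k(y)|\,dy .
\end{equation}
If $E_0$ lies in an open ball $B_R$, then so do all $E_k$, because $K$ has mass $1/2$ on each half-space bounded by a hyperplane through the origin.

\begin{lemma}\label{lem:J}
The sequence $J_h(E_{k+1},E_k)$ is non-increasing, and
\begin{equation}\label{eq:JP}
0\le P_{K,h}(E_k)-J_h(E_{k+1},E_k)\le\frac{|E_{k+1}\triangle E_k|}{2\sqrt h}.
\end{equation}
If $K=G$, then $P_h(E_{k+1})\le J_h(E_{k+1},E_k)\le P_h(E_k)$ and
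\begin{equation}\label{eq:EO}
\sum_{k\ge0}\|G_{h/2}*(\chi_{k+1}-\chi_k)\|_{L^2}^2\le\sqrt h\,P_h(E_0).
\end{equation}
\end{lemma}

\begin{proof}
Take $c=\chi_{k-1}(x)$ and $c=\chi_k(x)$ in \eqref{eq:min} and integrate. This gives the monotonicity and the lower bound in \eqref{eq:JP}. The upper bound is the triangle inequality. The remaining claims, which go back to \cite{EO}, follow from \eqref{eq:JP} and the identity
\[
2J_h(A,B)=P_h(A)+P_h(B)+h^{-1/2}\|G_{h/2}*(\chi_A-\chi_B)\|_{L^2}^2.\qedhere
\]
\end{proof}

We use two known facts about a bounded set $A$ of finite perimeter:
\begin{equation}\label{eq:Gamma}
\begin{gathered}
P_{K,h}(A)\le P_{\sigma_K}(A),\\
\liminf_{h\downarrow0}P_{K,h}(A_h)\ge P_{\sigma_K}(A)\quad\text{if }A_h\to A\text{ in }L^1 .
\end{gathered}
\end{equation}
See \cite[Proposition 4.6 and the proof of Theorem 5.4]{FL}, which build on \cite{AB,EO}.

\subsection{Level sets}

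For a bounded measurable function $v$ define the median filter
\[
\med_hv(x)\coloneqq\sup\big\{s:x\in T_h\{v>s\}\big\}.
\]
By monotone convergence, $\{\med_hv>s\}=T_h\{v>s\}$ for every $s$. The filter preserves order and commutes with translations and with the addition of constants. Hence it does not increase distances in the supremum norm, nor Lipschitz constants.

\begin{theorem}[{\cite{Evans,BG}, \cite[Theorem 3.3]{IPS}}]\label{thm:visc}
Let $K$ be admissible and $u_0\in C_c^\infty(\R^d)$. Then $u_h(\cdot,t)\coloneqq\med_h^{\lfloor t/h\rfloor}u_0$ converges locally uniformly on $\R^d\times[0,\infty)$ to the viscosity solution $u$, with datum $u_0$, of the level set equation associated with $K$. For $K=G$ this equation is $\partial_tu=|\nabla u|\dv(\nabla u/|\nabla u|)$.
\end{theorem}

The conditions in \cite{IPS} on integrals of $K$ over hyperplanes and paraboloids follow from Definition~\ref{def:kernel} by dominated convergence. The two conventions for the tie $K_h*\chi_E=1/2$ are exchanged by $v\mapsto-v$, which leaves the equation invariant.

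For $u_0\ge0$ and $s>0$ we write $E^s_0=\{u_0>s\}$ and $E^s(t)=\{u(\cdot,t)>s\}$. The latter set depends only on $E_0^s$ and not on $u_0$ \cite{CGG,ES1}. All $u_h(\cdot,t)$ vanish outside a fixed ball, and $E_h^s(t)=\{u_h(\cdot,t)>s\}$. Therefore
\begin{equation}\label{eq:L1}
|\{u(\cdot,t)=s\}|=0\quad\Longrightarrow\quad E_h^s(t)\to E^s(t)\text{ in }L^1 .
\end{equation}
A prescribed smooth set $E_0$ is written as $\{u_0>1\}$, with $1$ a regular value. Then $\{u=1\}$ is the level set flow of $\partial E_0$. It \emph{fattens} if one of its time slices has an interior point.

Finally, suppose that the track $\Ec=\{(x,t):x\in E(t)\}$ of a family of sets has finite perimeter in $\R^d\times(0,T)$, with outer normal $n=(n_x,n_t)$. Then $|\nabla\chi_{E(t)}|\,dt=|n_x|\,\Hm^d\res\partial^*\Ec$. The normal velocity $V\coloneqq-n_t/|n_x|$ is defined almost everywhere for this measure, and we set
\[
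D(T)\coloneqq\int_0^T\!\!\int_{\partial^*E(t)}V^2\,d\Hm^{d-1}\,dt .
\]
For the family $E^s$ we write $D^s(T)$.

\section{Dissipation under thresholding}\label{sec:diss}

In this section $E_0$ is any bounded set of finite perimeter. We prove that the scheme dissipates at least at the sharp rate, whether or not \eqref{eq:assumption} holds.

\begin{theorem}\label{thm:diss}
Suppose $E_h\to E$ in $L^1(\R^d\times(0,T))$ along a sequence $h\downarrow0$. Then the track of $E$ has finite perimeter in $\R^d\times(0,T)$, and along this sequence
\[
\limsup_{h\downarrow0}P_h(E_h(T))+c_0D(T)\le c_0P(E_0).
\]
\end{theorem}

\subsection{A localized energy inequality}

Define measures on $\R^d\times\R^d$ by
\[
dm_k(x,z)\coloneqq\frac1{2\sqrt h}\,G(z)\,|\chi_{k+1}(x)-\chi_k(x+\sqrt hz)|\,dx\,dz .
\]
The total mass of $m_k$ is $J_h(E_{k+1},E_k)$. With $w_k=G_h*\chi_k$, its $x$-marginal has the density
\[
\theta_k\coloneqq\frac1{2\sqrt h}\min(w_k,1-w_k).
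\]

\begin{lemma}\label{lem:m}
The following statements hold for all $k$ and $h$.
\begin{enumerate}[label=(\alph*)]
\item $\int e^{|z|}\,dm_k\le C(d)P(E_0)$.
\item $\int z\cdot X(x)\,dm_k=-2\sqrt h\int\dv X(x)\,dm_k$ for all $X\in C_c^1(\R^d;\R^d)$.
\item $\theta_k\ge|\nabla W(w_k)|$ for a fixed Lipschitz function $W$ on $[0,1]$ with $W(0)=0$ and $W(1)=c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\omega(z)=\|\chi_k-\chi_k(\cdot+\sqrt hz)\|_{L^1}$ is subadditive, and $\int G\omega=2\sqrt hP_h(E_k)$. Averaging $\omega(z)\le\omega(z')+\omega(z-z')$ over $z'\in B_1$ bounds $\omega$ on $B_1$ by $C\int G\omega$. Hence $\omega(z)\le C\sqrt h(1+|z|)P_h(E_k)$ for all $z$. By the triangle inequality,
\[
\|\chi_{k+1}-\chi_k\|_{L^1}\le2\sqrt h\big(J_h(E_{k+1},E_k)+P_h(E_k)\big)\le4\sqrt hP_h(E_k).
\]
Since $P_h(E_k)\le c_0P(E_0)$, the claim follows.

(b) We have $|\chi_{k+1}(x)-\chi_k(y)|=\chi_{k+1}(x)+(1-2\chi_{k+1}(x))\chi_k(y)$ and $zG=-2\nabla G$. So the first $z$-moment of $m_k$ has the density $(1-2\chi_{k+1})\nabla w_k$. This equals $2\sqrt h\,\nabla\theta_k$ a.e. Now integrate by parts.

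(c) Let $\mathsf N$ be the standard normal distribution function and $I=\mathsf N'\circ\mathsf N^{-1}$. For a standard Gaussian vector $Y$,
\[
w_k(x)=\mathbb E\big[\chi_k(x+\sqrt{2h}\,Y)\big],\qquad\sqrt{2h}\,\nabla w_k(x)=\mathbb E\big[Y\chi_k(x+\sqrt{2h}\,Y)\big].
\]
Among sets of given Gaussian measure, a half-space maximizes the first moment in a given direction. This gives the classical bound $\sqrt{2h}\,|\nabla w_k|\le I(w_k)$. So we may take $W'(r)=\min(r,1-r)/(\sqrt2I(r))$. This function is bounded, and $W(1)=2^{-1/2}\int_\R\mathsf N(-|r|)\,dr=c_0$.
\end{proof}

Pass to a subsequence along which the $\limsup$ in Theorem~\ref{thm:diss} is a limit, and put
\[
\Gamma\coloneqq c_0P(E_0)-\lim_hP_h(E_h(T)).
\]
By Lemma~\ref{lem:m}(a), we may assume that the $(x,t)$-marginals of
\[
m_{\lfloor t/h\rfloor}\,dt\qquad\text{and}\qquad\big(\tfrac12z\otimes z-\Id\big)\,m_{\lfloor t/h\rfloor}\,dt
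\]
converge weakly-$*$ on $\R^d\times(0,T)$ to a finite measure $\mu\ge0$ and a finite matrix-valued measure $S$. Since $W(w_{\lfloor t/h\rfloor})\to c_0\chi_\Ec$ in $L^1$, Lemma~\ref{lem:m}(c) yields
\begin{equation}\label{eq:mulower}
\mu\ge c_0\,|\nabla\chi_{E(t)}|\,dt .
\end{equation}

Localized minimality was used in \cite{LO2} to derive Brakke's inequality under \eqref{eq:assumption}. Here we compare $E_{k+1}$ with a deformation of $E_{k-1}$. This gives an inequality that is linear in $m_{k-1}$, so no assumption is needed to pass to the limit.

\begin{prop}\label{prop:local}
Let $\zeta>0$ be a function and $\xi$ a vector field such that $\zeta-1$ and $\xi$ are smooth and compactly supported in $\R^d\times(0,T)$. Then
\begin{equation}\label{eq:local}
-\Gamma\le\int\partial_t\zeta\,d\mu+\int\zeta\,\xi\otimes\xi:dS+\int\nabla(2\zeta\xi-\nabla\zeta):d(\mu\Id-S).
\end{equation}
\end{prop}

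\begin{proof}
Fix $k\ge1$ and evaluate $\zeta,\xi$ at time $kh$. For small $h$, the map $\Xi(y)=y+2h\xi(y)$ is a diffeomorphism. Use \eqref{eq:min} with $c=\chi_{k-1}(\Xi^{-1}(x))$, multiply by $\zeta(x)$ and integrate. After a change of variables, and with the names of $x$ and $y$ exchanged, we get
\begin{align*}
\int\zeta\,dm_k&\le\frac1{2\sqrt h}\iint\zeta(\Xi(y))\det\nabla\Xi(y)\,G_h(\Xi(y)-x)\,|\chi_k(x)-\chi_{k-1}(y)|\,dx\,dy\\
&=\int\omega_h\,dm_{k-1}.
\end{align*}
Here, with $y=x+\sqrt hz$,
\[
\omega_h(x,z)=\zeta(\Xi(y))\det\nabla\Xi(y)\,\exp\big(-\sqrt h\,z\cdot\xi(y)-h|\xi(y)|^2\big).
\]
Taylor expansion in $\sqrt h$ gives, with all functions evaluated at $x$,
\begin{align*}
\omega_h={}&\zeta+\sqrt h\,z\cdot(\nabla\zeta-\zeta\xi)+h\,z\otimes z:\big(\tfrac12\nabla^2\zeta-\nabla(\zeta\xi)\big)+2h\dv(\zeta\xi)\\
&+h\zeta\big(\tfrac12(z\cdot\xi)^2-|\xi|^2\big)+O\big(h^{3/2}e^{|z|}\big).
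\end{align*}
Apply Lemma~\ref{lem:m}(b) to the term of order $\sqrt h$ and Lemma~\ref{lem:m}(a) to the remainder. With $\mathsf s=\frac12z\otimes z-\Id$ we obtain
\begin{multline*}
\int\zeta\,dm_k-\int\zeta\,dm_{k-1}\\
\le h\int\Big(\zeta\,\xi\otimes\xi:\mathsf s+\nabla(2\zeta\xi-\nabla\zeta):(\Id-\mathsf s)\Big)\,dm_{k-1}+Ch^{3/2}.
\end{multline*}
Replacing $\zeta(\cdot,kh)$ by $\zeta(\cdot,(k-1)h)$ in the second integral on the left adds $h\int\partial_t\zeta\,dm_{k-1}+O(h^2)$ on the right. Sum over $1\le k\le N\coloneqq\lfloor T/h\rfloor-1$. For small $h$ the left-hand side telescopes to
\[
J_h(E_{N+1},E_N)-J_h(E_1,E_0)\ge P_h(E_h(T))-c_0P(E_0),
\]
by Lemma~\ref{lem:J} and \eqref{eq:Gamma}. Now let $h\downarrow0$.
\end{proof}

\subsection{Concentrating on the interface}

We test \eqref{eq:local} with functions that are uniformly small but have a prescribed derivative across $\partial^*\Ec$. The idea that a transport inequality determines the normal velocity in this way is taken from Mugnai and R\"oger \cite{MR}.

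\begin{proof}[Proof of Theorem~\ref{thm:diss}]
\emph{Step 1: Finite perimeter.} The spatial derivatives of $\chi_\Ec$ are controlled by \eqref{eq:mulower}. Let $v_k=G_{h/2}*\chi_k$ and $\Theta(v)=3v^2-2v^3$. Then
\[
|\Theta(v_{k+1})-\Theta(v_k)|\le6\,|v_{k+1}-v_k|\,\big(v_k(1-v_k)+|v_{k+1}-v_k|\big),
\]
and $\int v_k(1-v_k)=\sqrt hP_h(E_k)$. By \eqref{eq:EO} and Cauchy--Schwarz, the sum $\sum_{k\le T/h}\|\Theta(v_{k+1})-\Theta(v_k)\|_{L^1}$ stays bounded as $h\downarrow0$. Since $\Theta(v_{\lfloor t/h\rfloor})\to\chi_\Ec$ in $L^1$, the derivative $\partial_t\chi_\Ec$ is a finite measure.

\emph{Step 2: Two special cases of \eqref{eq:local}.} Choose first $\zeta=1$, and then $\xi=\nabla\zeta/(2\zeta)$:
\begin{align}
-\Gamma&\le\int\xi\otimes\xi:dS+2\int\nabla\xi:d(\mu\Id-S),\label{eq:I}\\
-\Gamma&\le\int\partial_t\zeta\,d\mu+\int\frac{\nabla\zeta\otimes\nabla\zeta}{4\zeta}:dS.\label{eq:II}
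\end{align}
By mollification, both hold for test functions of class $C^1$.

\emph{Step 3: Localization.} By De Giorgi's structure theorem, $\Hm^d$-almost all of $\partial^*\Ec$ is a union of disjoint Borel sets $C_i$ with the following property. There are $r_i\in C^1(\R^{d+1})$ such that $r_i=0$ and $(\nabla r_i,\partial_tr_i)=n$ on $C_i$. Fix $j$ and let
\[
C=(C_1\cup\dots\cup C_j)\cap\{|n_x|\ge1/j\}.
\]
For scalar or vector-valued $\lambda_i\in C_c^1(\R^d\times(0,T))$ put
\[
\phi_\delta=\sum_{i\le j}\lambda_i\,\delta\tanh(r_i/\delta).
\]
As $\delta\downarrow0$ we have $\phi_\delta\to0$ uniformly. Each first derivative $\partial\phi_\delta$ converges, boundedly and at every point, to $\sum_i\lambda_i\chi_{\{r_i=0\}}\partial r_i$. We can therefore pass to the limit in \eqref{eq:I} with $\xi=\phi_\delta$, and in \eqref{eq:II} with $\zeta=1+\phi_\delta$.

The resulting inequalities contain no derivatives of the $\lambda_i$. By bounded approximation $(\mu+|S|)$-a.e., they extend to bounded Borel functions $\lambda_i$. Let $\lambda$ be a bounded Borel function. Take $\lambda_i=\lambda n_x\chi_{C\cap C_i}$ in the first inequality and $\lambda_i=\lambda\chi_{C\cap C_i}$ in the second. Then
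\begin{align*}
-\Gamma&\le2\int_C\lambda\,n_x\otimes n_x:d(\mu\Id-S),\\
-\Gamma&\le\int_C\lambda n_t\,d\mu+\frac14\int_C\lambda^2\,n_x\otimes n_x:dS .
\end{align*}
The first right-hand side is linear in $\lambda$ and bounded below, so it vanishes identically. Thus $n_x\otimes n_x:S=|n_x|^2\mu$ on $C$. The second inequality with $\lambda=-2n_t/|n_x|^2$ now reads
\[
\Gamma\ge\int_C\frac{n_t^2}{|n_x|^2}\,d\mu .
\]
Use \eqref{eq:mulower} and let $j\to\infty$ to obtain $\Gamma\ge c_0D(T)$.
\end{proof}

\section{Energy balance of the level set flow}\label{sec:flow}

We now bound the loss of area of the limit flow from above. The proofs of the statements in this section are given in Section~\ref{sec:proofs}.

\subsection{Generic level sets}

Let $0\le u_0\in C_c^\infty(B_R)$. Since $u$ vanishes outside $B_R$, we may regard it as the viscosity solution on a large flat torus $\Tor$. For $0<\eps\le1$ let $u^\eps$ be the smooth solution on $\Tor\times[0,\infty)$ of
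\[
\partial_tu^\eps=-gH,\qquad g\coloneqq\sqrt{\eps^2+|\nabla u^\eps|^2},\qquad H\coloneqq-\dv\frac{\nabla u^\eps}g,
\]
with datum $u_0$. This is the approximation of Evans and Spruck \cite[Section 4]{ES1}. The functions $u^\eps$ are uniformly Lipschitz in $(x,t)$ and converge to $u$, uniformly on bounded time intervals. By the coarea formula, $D^s(T)$ is then defined for a.e.\ $s$ and measurable in $s$.

The periodic graphs $\Sigma_t\subset\R^{d+1}$ of $u^\eps(\cdot,t)/\eps$ move by mean curvature. They have normal $\nu=(-\nabla u^\eps,\eps)/g$, mean curvature $H$ and area element $g\,dx/\eps$. We write $A$ for their Weingarten map and $\Box=\partial_t-\Delta_{\Sigma_t}$ for the heat operator along the normal motion.

As in \cite{UL}, we call $u_0$ \emph{well-prepared} if
\[
M\coloneqq\sup_{0<\eps\le1}\int_\Tor|H(x,0)|\,dx<\infty .
\]
This can be arranged by relabeling the levels; compare \cite[Lemma 2.1]{ES4}.

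\begin{lemma}\label{lem:prepared}
Let $[a,b]\subset(0,\infty)$ consist of regular values of $u_0$. Let $\vartheta$ be smooth with $\vartheta(0)=0$. Suppose that $\vartheta'$ is positive on $(a,b)$, zero elsewhere, and first non-decreasing, then non-increasing. Then $\vartheta(u_0)$ is well-prepared.
\end{lemma}

The main tool is a non-collapsing estimate. It is a two-sided version of the maximum principle of Andrews \cite{Andrews,ALM}, including the gradient term found by Brendle \cite{Brendle}. That term lets us impose the differential inequality on $\log\Phi$ rather than on $\Phi$. A related logarithmic inequality for the separation of sheets appears in \cite{BK}.

\begin{lemma}\label{lem:noncollapse}
Let $\Phi>0$ be a smooth periodic function on the flow $(\Sigma_t)$ with $\Box\log\Phi\ge|A|^2$. If
\begin{equation}\label{eq:balls}
2\,|\langle q-p,\nu(p)\rangle|\le\Phi(p)\,|q-p|^2\qquad\text{for all }p,q\in\Sigma_t
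\end{equation}
holds at $t=0$, then it holds for all $t\ge0$. In particular, all principal curvatures lie in $[-\Phi,\Phi]$.
\end{lemma}

We use it to show that the dissipation of the graphs cannot concentrate.

\begin{prop}\label{prop:UI}
If $u_0$ is well-prepared, then for every $T>0$
\[
\lim_{N\to\infty}\ \sup_{0<\eps\le1}\int_0^T\!\!\int_{\{|H|>N\}}H^2g\,dx\,dt=0 .
\]
\end{prop}

In the limit $\eps\downarrow0$ this gives the reverse of the usual energy inequality.

\begin{prop}\label{prop:reverse}
If $u_0$ is well-prepared, then for every $T>0$
\[
\int_0^\infty\big(P(E_0^s)-P(E^s(T))\big)\,ds\le\int_0^\infty D^s(T)\,ds .
\]
\end{prop}

\subsection{Surfaces}

In $\R^3$ the singular set is so small that a cut-off argument, as in \cite{MS,Payne}, suffices. The next statement is a routine consequence of \cite{BK}.

\begin{prop}\label{prop:R3}
Let $E_0\subset\R^3$ be smooth, bounded and open, and suppose that the level set flow of $\partial E_0$ does not fatten. Then this flow is a Lebesgue null set in space-time, and $P(E(t))+D(t)=P(E_0)$ for a.e.\ $t>0$.
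\end{prop}

\section{Convergence}\label{sec:conv}

Let $E_0$ be smooth, bounded and open. If the level set flow of $\partial E_0$ is a null set in space-time, then $E_h(t)\to E(t)$ for a.e.\ $t$, by \eqref{eq:L1}. So Theorem~\ref{thm:diss} applies to every sequence $h\downarrow0$ and every $T$. In particular, $D$ is defined, finite and continuous.

\begin{definition}
We call $E_0$ \emph{balanced} if the level set flow of $\partial E_0$ is a null set in space-time and
\[
P(E(t))+D(t)=P(E_0)\qquad\text{for a.e.\ }t>0 .
\]
\end{definition}

\begin{prop}\label{prop:criterion}
Thresholding converges strongly from every balanced set.
\end{prop}

\begin{proof}
Let $e(t)=c_0(P(E_0)-D(t))$. For a.e.\ $t$, \eqref{eq:Gamma} and Theorem~\ref{thm:diss} give
\[
e(t)=c_0P(E(t))\le\liminf_{h\downarrow0}P_h(E_h(t))\le\limsup_{h\downarrow0}P_h(E_h(t))\le e(t).
\]
The function $e$ is continuous and vanishes after the finite extinction time of the flow. The functions $t\mapsto P_h(E_h(t))$ are non-increasing, take values in $[0,e(0)]$, and converge to $e$ on a dense set. Hence they converge uniformly on $[0,\infty)$.
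\end{proof}

\begin{theorem}\label{thm:balance}
For $0\le u_0\in C_c^\infty(\R^d)$, the set $\{u_0>s\}$ is balanced for almost every $s>0$.
\end{theorem}

\begin{proof}
Suppose first that $u_0$ is well-prepared. Almost every $s$ is a regular value of $u_0$ for which $\{u=s\}$ is a null set. Fix $t>0$. For a.e.\ $s$ we also have $|\{u(\cdot,t)=s\}|=0$ and $P(E^s(t))<\infty$. Then \eqref{eq:L1}, \eqref{eq:Gamma} and Theorem~\ref{thm:diss} give
\[
P(E^s(t))+D^s(t)\le P(E^s_0).
\]
The right-hand side is integrable in $s$. By Proposition~\ref{prop:reverse}, equality must hold for a.e.\ $s$. Fubini's theorem gives the claim.

For general $u_0$, the positive regular values form an open set, which has full measure by Sard's theorem. Cover it by countably many intervals $(a,b)$ as in Lemma~\ref{lem:prepared}. On each of them $\vartheta$ is a diffeomorphism onto its image, and $\{u_0>s\}=\{\vartheta(u_0)>\vartheta(s)\}$. So the first case applies.
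\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:criterion}, it suffices to show that the sets in question are balanced. For (i) this is Theorem~\ref{thm:balance}, and for (ii) it is Proposition~\ref{prop:R3}.

For (iii), let $E_0$ first be strictly star-shaped. Its dilates $\lambda E_0$, $\frac12<\lambda<2$, are the superlevel sets of one function in $C_c^\infty$ for an interval of levels. By Theorem~\ref{thm:balance}, one of them is balanced. Being balanced is invariant under dilations, by parabolic scaling, so $E_0$ is balanced.

Now let $H\ge0$ on $\partial E_0$. For a short time the level set flow is the classical flow, and $H>0$ at positive times by the strong maximum principle. So the sets $E(\tau)$, for $\tau$ in a small interval, are again superlevel sets of one function in $C_c^\infty$. Hence some $E(\tau)$ is balanced. The semigroup property and the classical energy identity on $[0,\tau]$ show that $E_0$ is balanced.
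\end{proof}

\section{Proofs for Section~\ref{sec:flow}}\label{sec:proofs}

We use the standard evolution equations
\[
\Box\nu=|A|^2\nu,\qquad\Box H=|A|^2H,\qquad\Box A=|A|^2A,
\]
and the fact that $\Box$ annihilates the position vector. For smooth periodic $\phi$,
\begin{equation}\label{eq:transport}
\frac d{dt}\int_\Tor\phi\,g\,dx=\int_\Tor(\Box\phi-H^2\phi)\,g\,dx .
\end{equation}
We also need the estimate of Evans and Spruck \cite{ES4} for well-prepared data:
\begin{equation}\label{eq:ES}
\int_\Tor|H(x,t)|\,dx\le M\qquad\text{for all }t\ge0 .
\end{equation}
To recall its proof, note that at fixed $x$ we have $\partial_tH=\dv(\mathbf a\nabla(gH))$, where $\mathbf a>0$ is the Hessian of $\sqrt{\eps^2+|\cdot|^2}$ at $\nabla u^\eps$. Test this with $\tanh(gH/\delta)$ and let $\delta\downarrow0$.

\begin{proof}[Proof of Lemma~\ref{lem:prepared}]
On the compact set $\{a\le u_0\le b\}$ we have $|\nabla u_0|\ge c>0$. With $\beta(r)=r/\sqrt{\eps^2+r^2}$, we must bound the divergence of
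\[
\beta\big(\vartheta'(u_0)|\nabla u_0|\big)\frac{\nabla u_0}{|\nabla u_0|}
\]
on this set. For $r\ge0$ we have $\beta\le1$ and $r\beta'\le1$, and $\beta'$ is decreasing. So the divergence is at most $C+C\beta'(c\vartheta'(u_0))\,|\vartheta''(u_0)|$ in absolute value. By the coarea formula, it remains to observe that $\int_a^b\beta'(c\vartheta')|\vartheta''|\,ds\le2/c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:noncollapse}]
In this proof and the next, $\nabla$ acts on functions and tensors on $\Sigma_t$ as the covariant derivative.

Replace $\Phi$ by $e^{\delta(1+t)}\Phi$, and let $\delta\downarrow0$ at the end. So we may assume $\Box\log\Phi>|A|^2$, and that the quotient of the two sides of \eqref{eq:balls} has supremum less than $1$ at $t=0$. This quotient is periodic and tends to zero as $|q-p|\to\infty$. It extends continuously to the unit tangent bundle, with value $|\langle Ae,e\rangle|/\Phi$ as $q\to p$ in the direction $e$.

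If the lemma fails, there is thus a first time $t_0>0$ at which the extended quotient reaches $1$. Up to that time the principal curvatures satisfy $|\kappa_i|\le\Phi$. Set
\[
\rho=1/\Phi,\qquad\omega=q-p,\qquad Z(p,q,t)=\tfrac12|\omega|^2+\rho(p)\langle\omega,\nu(p)\rangle .
\]
For either orientation, $Z\ge0$ when $t\le t_0$. After reversing $\nu$ if necessary, one of two cases occurs at $t_0$.

\emph{Case 1: $Z(p,q,t_0)=0$ with $p\ne q$.} Then $\langle\omega,\nu\rangle=-|\omega|^2/(2\rho)<0$. Let $e_1,\dots,e_d$ be principal directions at $p$, so that $\nabla_i\nu=\kappa_ie_i$. Put
\[
\beta_i=1-\rho\kappa_i\in[0,2],\qquad\gamma_i=\frac{\langle\omega,e_i\rangle}{\langle\omega,\nu\rangle}.
\]
The first derivatives of $Z$ vanish. In $p$ this says $\nabla_i\rho=\beta_i\gamma_i$. In $q$ it says that $\nu+\omega/\rho$ is normal to $\Sigma_{t_0}$ at $q$. This vector is the mirror image of $\nu$ in $\omega^\perp$. Hence the mirror images $e_i'$ of the $e_i$ form an orthonormal tangent frame at $q$. In normal coordinates for the two frames,
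\[
\partial_{p_i}\partial_{q_i}Z=-\beta_i\langle e_i-\gamma_i\nu,e_i'\rangle=-\beta_i,
\]
because $e_i-\gamma_i\nu\perp\omega$. The product rule and the evolution equations give
\[
(\partial_t-\Delta_p-\Delta_q)Z=-2d+2\rho H+\Big(\Box\rho+|A|^2\rho-2\sum_i\kappa_i\gamma_i\nabla_i\rho\Big)\langle\omega,\nu\rangle .
\]
Since $\sum_i\beta_i=d-\rho H$, we find at the minimum
\[
0\ge\Big(\partial_t-\sum_i(\partial_{p_i}+\partial_{q_i})^2\Big)Z=\Big(\Box\rho+|A|^2\rho-2\sum_i\kappa_i\beta_i\gamma_i^2\Big)\langle\omega,\nu\rangle .
\]
From $\rho\kappa_i\ge-1$ we get $2\rho\kappa_i\ge-\beta_i$. Therefore $\Box\rho+|A|^2\rho\ge-|\nabla\rho|^2/\rho$. This means $\Box\log\Phi\le|A|^2$, a contradiction.

\emph{Case 2: $Ae=\Phi e$ for a unit tangent vector $e$ at $(p,t_0)$.} Along the geodesic $q(r)$ from $p$ in the direction $e$,
\[
Z(p,q(r),t_0)=-\tfrac16\rho\,r^3\,\langle(\nabla_eA)e,e\rangle+O(r^4).
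\]
Since $Z\ge0$, the cubic term vanishes. The tensor $B=\Phi\,\Id-A$ satisfies $0\le B\le2\Phi\,\Id$ for $t\le t_0$, and $Be=0$. Hence $\nabla\Phi=\langle(\nabla A)e,e\rangle$ at $p$, and in particular $\nabla_e\Phi=0$. By the Codazzi equations,
\[
\langle(\nabla_eB)e,Y\rangle=-\langle\nabla\Phi,Y\rangle\qquad\text{for every tangent vector }Y .
\]
Let $Y=\nabla\Phi/(2\Phi)$. Extend $e$ to a tangent field $X$ such that, at $(p,t_0)$, $\nabla_eX=Y$ and $\nabla_{e'}X=0$ for $e'\perp e$. The function $\langle BX,X\rangle$ is non-negative for $t\le t_0$ and vanishes at $(p,t_0)$. Using $Be=0$, we get at this point
\begin{align*}
0\ge\Box\langle BX,X\rangle&=\langle(\Box B)e,e\rangle-4\langle(\nabla_eB)e,Y\rangle-2\langle BY,Y\rangle\\
&\ge\Box\Phi-|A|^2\Phi+\frac{|\nabla\Phi|^2}\Phi=\Phi\,\big(\Box\log\Phi-|A|^2\big).
\end{align*}
This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:UI}]
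Where $|gH|$ is small we will use \eqref{eq:ES}. Elsewhere we prove that $H^2$ is integrable against an additional weight of size $\log(1/g)$.

\emph{Step 1: An improved curvature bound.} Let $L=1+\sup|Du_0|$ and $\Lambda=1+\sup\|D^2u_0\|$. The function $1/g=\nu_{d+1}/\eps$ solves $\Box(1/g)=|A|^2/g$, so $g\le L$ by the maximum principle. Thus
\[
\ell\coloneqq1+\log(L/g)\ge1\qquad\text{satisfies}\qquad\Box\ell=|A|^2+|\nabla\ell|^2 .
\]
Let $\psi\ge0$ be the periodic solution of the linear problem
\[
\Box\psi=|\nabla\ell|^2,\qquad\psi(\cdot,0)=0 .
\]
Then $\Phi=\Lambda e^{-\psi}/g$ satisfies $\Box\log\Phi=|A|^2$. If $p,q\in\Sigma_0$ lie over $x,x'$, then
\[
2\,|\langle q-p,\nu(p)\rangle|=\frac2g\,\big|u_0(x')-u_0(x)-Du_0(x)(x'-x)\big|\le\frac\Lambda g\,|q-p|^2 .
\]
Lemma~\ref{lem:noncollapse} gives $g|\kappa_i|\le\Lambda e^{-\psi}$ at all times. So $f\coloneqq gH/(d\Lambda)$ satisfies
\begin{equation}\label{eq:f}
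|f|\le e^{-\psi}\le1,\qquad f^2|A|^2\le H^2,\qquad\Box f=2\langle\nabla\ell,\nabla f\rangle .
\end{equation}
The last identity holds because $H$ and $1/g$ both solve $\Box\phi=|A|^2\phi$.

\emph{Step 2: A subsolution that vanishes where $f$ does.} Let $Q=\frac14e^{-8\psi}\le\frac14$. Then
\[
\Box Q=-8Q|\nabla\ell|^2-\frac{|\nabla Q|^2}Q .
\]
On $\{f\ne0\}$ put $\varrho=\log|f|+Q$ and $X=\nabla\log|f|=\nabla\varrho-\nabla Q$. By \eqref{eq:f} and Young's inequality,
\begin{align*}
\Box\log|f|=2\langle\nabla\ell,X\rangle+|X|^2&\le4Q|\nabla\ell|^2+\frac{|X|^2}{2Q}\\
&\le4Q|\nabla\ell|^2+\frac{|\nabla\varrho|^2+|\nabla Q|^2}Q .
\end{align*}
Adding the two relations gives $\Box\varrho\le|\nabla\varrho|^2/Q-4Q|\nabla\ell|^2$.

Let $y=e^{-8\varrho}=f^{-8}e^{-8Q}$. Since $e^2<8$, we have $\frac18f^{-8}\le y\le f^{-8}$. By \eqref{eq:f}, therefore,
\[
y\ge\frac18,\qquad Q\ge\frac{f^8}4\ge\frac1{32y}.
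\]
For $F=-24y$ we have $\nabla F=192y\nabla\varrho$ and
\begin{align*}
\Box F=192y\big(\Box\varrho+8|\nabla\varrho|^2\big)&\le192y\,(32y+64y)|\nabla\varrho|^2-24|\nabla\ell|^2\\
&=\tfrac12|\nabla F|^2-24|\nabla\ell|^2 .
\end{align*}
Define $\Psi=e^F$ on $\{f\neq0\}$ and $\Psi=0$ elsewhere. This is a smooth function of $f$ and $Q$, vanishing to infinite order at $f=0$. On $\{f\ne0\}$ it satisfies
\[
\Box\Psi\le-\Psi\big(\tfrac12|\nabla F|^2+24|\nabla\ell|^2\big),\qquad e^{-24f^{-8}}\le\Psi\le e^{-3f^{-8}}\le f^2 .
\]

\emph{Step 3: The weighted estimate.} Using $\ell\ge1$, Young's inequality and \eqref{eq:f}, we obtain
\[
\Box(\ell\Psi)=\ell\,\Box\Psi+\Psi\big(|A|^2+|\nabla\ell|^2\big)-2\langle\nabla\Psi,\nabla\ell\rangle\le\Psi|A|^2\le H^2 .
\]
Apply \eqref{eq:transport} to $\phi=1+\ell\Psi$. Since $g\le g\ell\le L$ and $\Psi\le1$, it follows that
\[
\int_0^T\!\!\int_\Tor\ell\,\Psi H^2g\,dx\,dt\le2L|\Tor| .
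\]

\emph{Step 4: Conclusion.} Let $\delta>0$ and $N>d\Lambda$. Where $|f|\le\delta$ we have $H^2g\le d\Lambda\delta|H|$. Where $|f|>\delta$ and $|H|>N$ we have $\Psi\ge e^{-24\delta^{-8}}$ and $g\le d\Lambda/N$, hence $\ell\ge\log(N/(d\Lambda))$. By \eqref{eq:ES} and Step 3,
\[
\int_0^T\!\!\int_{\{|H|>N\}}H^2g\,dx\,dt\le d\Lambda MT\delta+\frac{2L|\Tor|\,e^{24\delta^{-8}}}{\log(N/(d\Lambda))}.
\]
The right-hand side does not depend on $\eps$. Let $N\to\infty$ and then $\delta\downarrow0$.
\end{proof}

The next proof uses three standard results on hypersurface flows.
\begin{enumerate}[label=(B\arabic*)]
\item Smooth mean curvature flows with locally uniformly bounded area have a subsequence converging to an integral Brakke flow \cite[Theorem 7.1]{Ilmanen}.
\item If a Brakke flow $(\lambda_t)$ has unit density for a.e.\ $t$, then $\lambda_t\,dt$-almost every point has a space-time neighborhood in which the support is a $C^{1,\alpha}$ family of graphs; see \cite[6.12]{Brakke} and \cite{KT}. The Gaussian density at such a point is at most $1$.
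\item If smooth proper flows converge to a Brakke flow, then the convergence is smooth, with multiplicity one, near each point of the limit with Gaussian density at most $1$ \cite{White}.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:reverse}]
\emph{Step 1: No area is lost as $\eps\downarrow0$.} This step follows \cite{ES4}. From $g\le\eps+|\nabla u^\eps|^2/g$, an integration by parts and \eqref{eq:ES}, we get at each time
\begin{equation}\label{eq:TV}
\int_\Tor g\,dx\le\eps|\Tor|+M\|u^\eps-u\|_{L^\infty}+\int_\Tor|\nabla u|\,dx .
\end{equation}
For $s\in\R$ let $\lambda_t^{\eps,s}$ be the area measure of the graph of $(u^\eps(\cdot,t)-s)/\eps$ in $\Tor\times\R$. This graph is a vertical translate of $\Sigma_t$. Let $\eta$ be the standard Gaussian density in the vertical variable. For every Borel function $\phi\ge0$ on $\Tor$,
\begin{equation}\label{eq:slice}
\int_\R\int\phi\,\eta\,d\lambda_t^{\eps,s}\,ds=\int_\Tor\phi\,g\,dx .
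\end{equation}
Put
\[
\lambda^s_t=\Hm^d\res(\partial^*E^s(t)\times\R),\qquad a_\eps(s,t)=\int\eta\,d\lambda_t^{\eps,s}.
\]
Here $E^s(t)=\Tor$ has no boundary if $s<0$.

If $|\{u(\cdot,t)=s\}|=0$, the subgraphs converge locally in $L^1$ to $E^s(t)\times\R$. By lower semicontinuity of the perimeter,
\begin{equation}\label{eq:lsc}
\liminf_{\eps\downarrow0}\int_O\eta\,d\lambda_t^{\eps,s}\ge\int_O\eta\,d\lambda_t^s\qquad\text{for all open }O\subset\Tor\times\R .
\end{equation}
In particular, $\liminf a_\eps(s,t)\ge P(E^s(t))$ for a.e.\ $(s,t)$. By \eqref{eq:TV}, \eqref{eq:slice} and the coarea formula, the opposite inequality holds for the $\limsup$ of the integrals over $\R\times(0,T)$. Hence $a_\eps\to P(E^s(t))$ in $L^1(\R\times(0,T))$.

Fix a sequence $\eps\downarrow0$ such that, for a.e.\ $s$, this convergence holds for a.e.\ $t$ and in $L^1(0,T)$. In view of \eqref{eq:lsc}, for a.e.\ $s$ we then have the narrow convergences
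\begin{equation}\label{eq:narrow}
\eta\lambda_t^{\eps,s}\to\eta\lambda_t^s\quad\text{for a.e.\ }t,\qquad\eta\lambda_t^{\eps,s}\,dt\to\eta\lambda_t^s\,dt .
\end{equation}

\emph{Step 2: One level.} Fix $N>0$ and let
\[
b_\eps(s)=\int_0^T\!\!\int\min(H^2,N^2)\,\eta\,d\lambda_t^{\eps,s}\,dt .
\]
Suppose that \eqref{eq:narrow} holds and that the track $\Ec^s$ of $E^s$ has finite perimeter. We claim that $\limsup_\eps b_\eps(s)\le D^s(T)$.

Pass to a subsequence realizing the $\limsup$. By \eqref{eq:narrow}, the areas are locally bounded at a.e.\ time, and such bounds propagate forward in time. By (B1), applied to the periodic lifts, a further subsequence converges to a Brakke flow on $(0,T)$. This flow equals $\lambda_t^s$ for a.e.\ $t$, so it has unit density. By (B2) and (B3), the convergence is smooth on an open space-time set $U$ of full $\lambda_t^s\,dt$-measure.

In $U$ the limit is a smooth mean curvature flow. Its track and $\partial^*\Ec^s\times\R$ have the same tangent plane almost everywhere on their intersection. So its squared mean curvature equals $V^2$ almost everywhere. For $\phi\in C_c(U;[0,1])$, smooth convergence and \eqref{eq:narrow} now give
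\[
\limsup_\eps b_\eps(s)\le\int_0^T\!\!\int\big(\phi V^2+(1-\phi)N^2\big)\,\eta\,d\lambda_t^s\,dt .
\]
The claim follows as $\phi\uparrow\chi_U$.

\emph{Step 3: Integration over the levels.} We have $b_\eps(s)\le N^2\int_0^Ta_\eps(s,t)\,dt$, and this bound converges a.e.\ and in $L^1(\R)$. By \eqref{eq:slice} and Fatou's lemma,
\[
\limsup_\eps\int_0^T\!\!\int_\Tor\min(H^2,N^2)\,g\,dx\,dt\le\int_0^\infty D^s(T)\,ds .
\]
By Proposition~\ref{prop:UI}, the truncation at $N^2$ can be removed. On the other hand, \eqref{eq:transport} with $\phi=1$ and \eqref{eq:TV} give
\[
\liminf_\eps\int_0^T\!\!\int_\Tor H^2g\,dx\,dt\ge\int|\nabla u_0|\,dx-\int|\nabla u(\cdot,T)|\,dx .
\]
The coarea formula completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:R3}]
Let $\mathcal M=\{u=1\}$ be the level set flow of $\partial E_0$. Since it does not fatten, \cite[Theorems 1.1, 1.8 and 1.9(a)]{BK} give the following.
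\begin{itemize}
\item $\mathcal M$ is smooth at almost every time and is the support of a multiplicity one Brakke flow.
\item $\mathcal M$ agrees with the innermost and the outermost flow, that is, with the space-time boundaries of $\{u\le1\}$ and $\{u\ge1\}$.
\item $\mathcal M$ is a smooth mean curvature flow outside a closed set $\mathcal S$ of parabolic Minkowski dimension at most $1$.
\end{itemize}
So $\mathcal M$ is a null set, and $u-1$ changes sign across $\mathcal M\setminus\mathcal S$. Thus $\partial^*E(t)=\mathcal M_t$ and $V^2=H^2$ for a.e.\ $t$, where $H$ is now the mean curvature of $\mathcal M_t$. The set $\mathcal S$ is compact and stays away from $t=0$. By the monotonicity formula, $\Hm^2(\mathcal M_t\cap B_r(x))\le Cr^2$ for a.e.\ $t$.

Choose smooth $\zeta_r\colon\R^3\times\R\to[0,1]$ that vanish near $\mathcal S$, equal $1$ outside the parabolic $r$-neighborhood of $\mathcal S$, and satisfy $|\partial_t\zeta_r|+|\nabla^2\zeta_r|\le Cr^{-2}$. This neighborhood is covered by $Cr^{-3/2}$ parabolic balls of radius $r$. Its measure with respect to $\Hm^2\res\mathcal M_t\,dt$ is therefore at most $Cr^{5/2}$. Now integrate the classical identity
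\[
\frac d{dt}\int_{\mathcal M_t}\zeta_r\,d\Hm^2=\int_{\mathcal M_t}\big(\partial_t\zeta_r-\dv_{\mathcal M_t}\nabla\zeta_r-\zeta_rH^2\big)\,d\Hm^2
\]
from $0$ to a smooth time. The first two terms on the right contribute $O(r^{1/2})$. Letting $r\downarrow0$ gives the claim.
\end{proof}

\section{General kernels}\label{sec:kernels}

Let $K$ be admissible. The proof of Theorem~\ref{thm:aniso} uses only Section~\ref{sec:prop}.

\subsection{A monotone total curvature}

A \emph{sign field} for a pair $(v,w)$ of bounded measurable functions is a measurable map $\tau\colon\R^d\times\R^d\to[-1,1]$ with
\[
\tau(x,y)\,\big(v(x)-w(y)\big)=|v(x)-w(y)| .
\]
Its marginals are
\[
\alpha_\tau(x)=\int K_h(x-y)\tau(x,y)\,dy,\qquad\beta_\tau(y)=\int K_h(x-y)\tau(x,y)\,dx .
\]
Define
\[
\mathcal Q_h(v,w)\coloneqq\frac1{2\sqrt h}\inf_\tau\big(\|\alpha_\tau\|_{L^1}+\|\beta_\tau\|_{L^1}\big).
\]
Replacing $\tau(x,y)$ by $-\tau(y,x)$ shows that $\mathcal Q_h$ is symmetric. It is a two-step analogue of the integral in \eqref{eq:ES} and of the nonlocal total curvature in \cite{KL}. The following argument resembles the monotonicity of the marginal error in Sinkhorn's algorithm.

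\begin{lemma}\label{lem:Qmono}
For all bounded measurable $v,w$ we have $\mathcal Q_h(\med_hw,w)\le\mathcal Q_h(v,w)$. Consequently, the iterates $v_k=\med_h^kv_0$ satisfy $\mathcal Q_h(v_{k+1},v_k)\le\mathcal Q_h(v_0,v_0)$.
\end{lemma}

\begin{proof}
Let $\tau$ be a sign field for $(v,w)$ with integrable marginals. Let $\sigma^-\le\sigma^+$ be the smallest and the largest sign field for $(\med_hw,w)$. Since $\med_hw(x)$ is a median of $w$ for the weight $K_h(x-\cdot)$, we have $\alpha_{\sigma^-}\le0\le\alpha_{\sigma^+}$. For $c\in[-2,2]$ put
\[
\sigma_c=\max\big(\sigma^-,\min(\sigma^+,\tau+c)\big).
\]
Then $c\mapsto\alpha_{\sigma_c}(x)$ is continuous and non-decreasing, and runs from $\alpha_{\sigma^-}(x)$ to $\alpha_{\sigma^+}(x)$. Its least zero $c(x)$ is measurable in $x$. So $\sigma(x,y)=\sigma_{c(x)}(x,y)$ is a sign field for $(\med_hw,w)$ with $\alpha_\sigma=0$.

For fixed $x$, the difference $\sigma(x,y)-\tau(x,y)$ has one sign for all $y$. Indeed, if $\med_hw(x)>v(x)$, then $\tau\le\sigma^-$. If $\med_hw(x)<v(x)$, then $\tau\ge\sigma^+$. If the two values agree, then $\sigma^-\le\tau\le\sigma^+$, and the difference has the sign of $c(x)$. Hence
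\[
\|\beta_\sigma-\beta_\tau\|_{L^1}\le\iint K_h(x-y)\,|\sigma-\tau|\,dy\,dx=\|\alpha_\sigma-\alpha_\tau\|_{L^1}=\|\alpha_\tau\|_{L^1}.
\]
This proves the first claim. The second follows by induction and symmetry.
\end{proof}

\begin{lemma}\label{lem:initial}
Let $0\le u_0\in C_c^\infty(\R^d)$.
\begin{enumerate}[label=(\alph*)]
\item $\|\med_hu_0-u_0\|_{L^\infty}=o(\sqrt h)$ as $h\downarrow0$.
\item If $[a,b]\subset(0,\infty)$ consists of regular values and $v_0=\min(\max(u_0,a),b)$, then $\sup_h\mathcal Q_h(v_0,v_0)<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise there are $\delta>0$ and points $x_h$ with $|\med_hu_0(x_h)-u_0(x_h)|>\delta\sqrt h$ and $\nabla u_0(x_h)\to\xi$ along a sequence $h\downarrow0$. The functions $(u_0(x_h+\sqrt hz)-u_0(x_h))/\sqrt h$ converge to $\xi\cdot z$. So one of the sets $\{\pm\xi\cdot z\ge\delta\}$ has $K$-mass at least $1/2$, and by evenness both do. Then $K$ vanishes on $\{|\xi\cdot z|<\delta\}$, contrary to Definition~\ref{def:kernel}.

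(b) Let $\kappa\colon\R\to[0,1]$ be Lipschitz, equal to $1$ on $[a,b]$, and supported in a compact set of positive regular values. Then
\[
\tau(x,y)=\sgn\big(u_0(x)-u_0(y)\big)\,\max\{\kappa(r):r\text{ between }u_0(x)\text{ and }u_0(y)\}
\]
is an antisymmetric sign field for $(v_0,v_0)$, so $\beta_\tau=-\alpha_\tau$. Moreover,
\begin{align*}
|\alpha_\tau(x)|\le{}&\kappa(u_0(x))\,\Big|\int K(z)\sgn\big(u_0(x+\sqrt hz)-u_0(x)\big)\,dz\Big|\\
&+C\int K(z)\,|u_0(x+\sqrt hz)-u_0(x)|\,dz .
\end{align*}
The second term has $L^1$ norm $O(\sqrt h)$. The first is supported in a compact set on which $\nabla u_0\ne0$. There, with $n=\nabla u_0(x)/|\nabla u_0(x)|$, the sign equals $\sgn(n\cdot z)$ unless $|n\cdot z|\le C\sqrt h|z|^2$. This exceptional set occupies a fraction at most $C\sqrt h\,r$ of the sphere of radius $r$. So its $K$-mass is at most $C\sqrt h\int_0^\infty r^d(1+r)^{-p}\,dr=O(\sqrt h)$. Since $\int K(z)\sgn(n\cdot z)\,dz=0$, we conclude that $\|\alpha_\tau\|_{L^1}\le C\sqrt h$.
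\end{proof}

\subsection{Convergence in the mean over the levels}

\begin{proof}[Proof of Theorem~\ref{thm:aniso}]
Fix $t\in[0,T]$ and let $k=\lfloor t/h\rfloor$. Abbreviate
\[
A^s=E_h^s(t+h),\qquad B^s=E_h^s(t),\qquad F^s=E^s(t).
\]
Let $[a,b]$ and $v_0$ be as in Lemma~\ref{lem:initial}(b). By Lemmas~\ref{lem:Qmono} and~\ref{lem:initial}, there is a sign field $\tau$ for $(v_{k+1},v_k)$ with $\|\alpha_\tau\|_{L^1}+\|\beta_\tau\|_{L^1}\le C\sqrt h$.

For $a<s<b$ we have $A^s=\{v_{k+1}>s\}$ and $B^s=\{v_k>s\}$. So $\tau$ is also a sign field for $(\chi_{A^s},\chi_{B^s})$. Together with $|\tau|\le1$, this gives
\[
2\sqrt h\,J_h(A^s,B^s)=\int_{A^s}\alpha_\tau-\int_{B^s}\beta_\tau,\qquad2\sqrt h\,P_{K,h}(F^s)\ge\int_{F^s}\alpha_\tau-\int_{F^s}\beta_\tau .
\]
Subtracting and using \eqref{eq:Gamma}, we find
\[
J_h(A^s,B^s)-P_{\sigma_K}(F^s)\le\frac1{2\sqrt h}\Big(\int_{A^s\triangle F^s}|\alpha_\tau|+\int_{B^s\triangle F^s}|\beta_\tau|\Big).
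\]
Integrate in $s$. By the layer-cake formula and Theorem~\ref{thm:visc},
\[
\int_a^b\big(J_h(A^s,B^s)-P_{\sigma_K}(F^s)\big)_+ds\le C\max_{t'\in\{t,t+h\}}\|u_h(\cdot,t')-u(\cdot,t)\|_{L^\infty}\to0 .
\]
By Lemma~\ref{lem:J} and \eqref{eq:Gamma}, the integrand is at most $P_{\sigma_K}(E_0^s)$, which is integrable over $(0,\infty)$. By Sard's theorem, countably many such intervals cover almost all of $(0,\infty)$. So the integral over $(0,\infty)$ tends to zero as well.

We may replace $J_h(A^s,B^s)$ by $P_{K,h}(B^s)$. Indeed, let $u_0$ be supported in $B_R$. Then \eqref{eq:JP}, the contraction property of $\med_h$ and Lemma~\ref{lem:initial}(a) give
\[
\int_0^\infty\big|P_{K,h}(B^s)-J_h(A^s,B^s)\big|\,ds\le\frac{|B_R|}{2\sqrt h}\,\|\med_hu_0-u_0\|_{L^\infty}\to0 .
\]
Finally, $(P_{\sigma_K}(F^s)-P_{K,h}(B^s))_+\to0$ for a.e.\ $s$, by \eqref{eq:L1} and \eqref{eq:Gamma}. This function is dominated by $P_{\sigma_K}(F^s)$, which is integrable in $s$ because $u(\cdot,t)$ is Lipschitz with compact support. We have shown that for every $t$
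\[
\int_0^\infty\big|P_{K,h}(E_h^s(t))-P_{\sigma_K}(E^s(t))\big|\,ds\to0 .
\]
The estimates above also bound this integral uniformly in $t$ and small $h$. Integrating over $(0,T)$ finishes the proof.
\end{proof}

\end{document}
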